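# Meromorphic continuation of Selberg and Ruelle zeta functions for geometrically finite and relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Selberg and Ruelle zeta functions of every geometrically finite rank one locally symmetric orbifold extend meromorphically to $\mathbb C$. The cusps may have any rank and any holonomy, and the twist may be any finite-dimensional representation with non-expanding cusp monodromy. This follows from a theorem in higher rank: the multivariable Ruelle zeta function of a relatively Anosov group is a quotient of two meromorphic Fredholm determinants. The proof replaces symbolic dynamics by a smooth coding that counts each closed orbit exactly once.

## 1. Introduction

### 1.1 Rank one

Let $\mathbb H$ be a real, complex, quaternionic or octonionic hyperbolic space with maximal sectional curvature $-1$, and let $G=\operatorname{Isom}(\mathbb H)$. Let $A=\{a_t\}$ be the translations along a geodesic, and let $M$ be the compact group fixing that geodesic pointwise. Write $\mathfrak n=\mathfrak g_1\oplus\mathfrak g_2$ and $\bar{\mathfrak n}=\mathfrak g_{-1}\oplus\mathfrak g_{-2}$, where $\operatorname{Ad}(a_t)=e^{jt}$ on $\mathfrak g_j$.

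Let $\Gamma<G$ be discrete and geometrically finite [Bo1]. A *primitive closed orbit* $c$ is a $\Gamma$-orbit of pairs $(\gamma^-,\gamma^+)$, the repelling and attracting fixed points of a loxodromic element. The stabilizer of such a pair is $F_c\rtimes\langle\gamma_c\rangle$, where $F_c$ is finite and $\gamma_c$ translates towards $\gamma^+$. We conjugate it into $MA$, so that $F_c\subset M$ and $\gamma_c=m_ca_{\ell_c}$. If $\Gamma$ is torsion-free or Fuchsian, then $F_c$ is trivial.

A representation $\chi:\Gamma\to GL(W)$ on a finite-dimensional complex space has *non-expanding cusp monodromy* if all eigenvalues of $\chi(m)$ have modulus one for every parabolic $m$. For such $\chi$ and a finite-dimensional unitary representation $\sigma$ of $M$, put

$$R(s;\sigma,\chi)=\prod_c\det\big(1-e^{-s\ell_c}\,\chi(\gamma_c)\otimes\sigma(m_c)\big),$$

$$Z(s;\sigma,\chi)=\prod_c\prod_{k\ge0}\det\big(1-e^{-s\ell_c}\,\chi(\gamma_c)\otimes\sigma(m_c)\otimes S^k\operatorname{Ad}(m_ca_{\ell_c})|_{\bar{\mathfrak n}}\big).$$

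Each determinant is taken on the $F_c$-invariant vectors.

**Theorem A.** *For all $\Gamma,\sigma,\chi$ as above, $R(s;\sigma,\chi)$ and $Z(s;\sigma,\chi)$ converge for large $\operatorname{Re}s$ and extend meromorphically to $\mathbb C$.*

### 1.2 Higher rank

Let $\Gamma$ be a non-elementary relatively hyperbolic group [Bo2]. Thus $\Gamma$ acts properly discontinuously by isometries on a proper geodesic Gromov hyperbolic space $X$, with limit set $\Lambda=\partial X$. There is an invariant family of horoballs, centred at the parabolic points and pairwise at distance at least $1$, outside which the action is cocompact. Fix $o\in X$ and write $g_n\to a$ for $g_no\to a\in\Lambda$.

A representation $\rho:\Gamma\to SL(V)$ on a real vector space is *relatively Anosov* (relatively $P_1$-Anosov in [ZZ]) if there are continuous equivariant maps assigning to $x\in\Lambda$ a line $\xi(x)$ and a hyperplane $\xi^*(x)$ such that:

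* $\xi(x)\subset\xi^*(y)$ if and only if $x=y$;
* if $g_n\to a$ and $g_n^{-1}\to b$, then $\rho(g_n)$ converges in $\mathbb P(\operatorname{End}V)$ to the rank one map with image $\xi(a)$ and kernel $\xi^*(b)$.

Let $\rho_k:\Gamma\to SL(V_k)$, $1\le k\le r$, be relatively Anosov. Let $\ell(\gamma)\in\mathbb R^r$ be the vector of logarithms of the spectral radii of the $\rho_k(\gamma)$. Define $c$, $F_c$, $\gamma_c$ and non-expanding cusp monodromy as before, and put

$$\zeta(s;\chi)=\prod_c\det\big(1-e^{-s\cdot\ell(\gamma_c)}\chi(\gamma_c)\,\big|\,W^{F_c}\big),\qquad s\in\mathbb C^r .$$

**Theorem B.** *If $\chi$ has non-expanding cusp monodromy, this product converges when all $\operatorname{Re}s_k$ are large and extends meromorphically to $\mathbb C^r$. More precisely,*

$$\zeta(s;\chi)=\frac{\det(1-\mathcal L^+(s))}{\det(1-\mathcal L^-(s))}$$

*for meromorphic families $\mathcal L^\pm(s)$ of trace class transfer operators on fixed Hilbert spaces. On each bounded set, $\mathcal L^\pm$ is a holomorphic family plus finitely many terms $f(s)K(s)$, with $f$ a meromorphic function and $K$ a holomorphic family of rank at most one. The poles of $\mathcal L^\pm$ lie on hyperplanes $a\cdot s\in\mathbb Z$, for finitely many $a\in\mathbb Z_{>0}^r$.*

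For example, if $\rho$ is a cusped Hitchin representation into $SL(d,\mathbb R)$, all exterior powers $\bigwedge^k\rho$, $1\le k<d$, are relatively Anosov [CZZ]. Hence $\prod_c(1-e^{-\varphi(\lambda(\rho(\gamma_c)))})$, where $\lambda$ is the Jordan projection, is a meromorphic function of the complex linear form $\varphi$.

### 1.3 Previous results and what is new

Meromorphic continuation was known in the following cases.

* **No cusps.** For compact and convex cocompact quotients, see Selberg [Se], Ruelle [Rue], Fried [Fri] and Patterson–Perry [PP]. For Anosov groups, see Delarue–Monclair–Sanders [DMS] and, in several variables, Guedes Bonthonneau–Lefeuvre–Weich [GLW].
* **Finite volume.** Trace formula methods apply under assumptions on the cusps and the twist; see Gangolli–Warner [GW], Gon–Park [GP] and Pfaff [Pf].
* **Dimension two.** See Guillopé [Gu], Borthwick–Judge–Perry [BJP] and, for orbisurfaces with unitary twists, Doll–Pohl [DP]. Fedosova–Pohl [FP] treat non-expanding cusp monodromy when $\Gamma$ admits a strict transfer operator approach. They also show that the product diverges for all other twists. Pohl–Wabnitz [PW] and Wabnitz [Wa] construct such approaches for non-cocompact groups satisfying a condition on isometric spheres. The survey [Po] describes the current state.

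For geometrically finite real hyperbolic manifolds of any dimension, Guillarmou–Mazzeo [GM] continued the resolvent of the Laplacian. They name the continuation of the Selberg zeta function as a further goal.

Theorem A solves that problem. To my knowledge it is new already for untwisted infinite-volume hyperbolic 3-manifolds with rank one cusps. In dimension two it makes the continuation theorem of [FP] unconditional. Theorem B appears to be the first such result for relatively Anosov groups with cusps in higher rank. We do not identify the zeros with Laplace resonances, and we prove no growth bounds.

### 1.4 Method

We take finitely many small cross sections. At each crossing the orbit stops with a probability that depends smoothly on the crossing point. If every closed orbit meets a point where this probability is one, the resulting weights count it exactly once (Proposition 5). No Markov property is needed. Moreover, the passages through a cusp give a sum over a *whole* lattice in a nilpotent group, with cutoff functions independent of the summand. Such sums can be continued without Diophantine conditions.

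Several ingredients are borrowed. The sections are constructed as in Bowen–Walters [BW]. Mixed coordinates for hyperbolic maps appear in Rugh [Rug], and trace class operators on anisotropic Gevrey spaces in Jézéquel [Jé]. The exterior algebra device is from Ruelle [Rue], Taylor expansion at the parabolic point from Mayer [Ma], and continuation by resolution of singularities from Atiyah [At].

## 2. The flow

Sections 2–6 prove Theorem B. We use the following standard facts, where $\Gamma_p$ denotes the stabilizer of a parabolic point $p$.

* Every sequence of distinct elements has a subsequence with $g_n\to a$ and $g_n^{-1}\to b$. Then $g_n\to a$ locally uniformly on $\Lambda\setminus\{b\}$. For sequences in $\Gamma_p$ we have $a=b=p$.
* A bounded set meets finitely many horoballs, and no horoball contains a geodesic line. Along a ray to a parabolic point, the distance to $\Gamma o$ tends to infinity.

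Let $\mathcal F=\prod_k\mathbb P(V_k)$ and $D=\dim\mathcal F$. Fix Euclidean norms $|\cdot|$ on the $V_k$ and a Riemannian metric on $\mathcal F$. We regard $\Lambda$ as a subset of $\mathcal F$ through $(\xi_1,\dots,\xi_r)$. A point of $\mathcal F$ is *transverse* to $b\in\Lambda$ if, for each $k$, its $k$-th line is not contained in $\xi_k^*(b)$. If $g_n\to a$ and $g_n^{-1}\to b$, then $g_n$ converges with all derivatives to the constant map $a$, locally uniformly on the dense open set of points transverse to $b$.

Put $Y=\{(x,y)\in\Lambda^2:x\ne y\}$ and

$$\mathcal G=\{(x,y,\pm v):(x,y)\in Y,\ v\in\xi_1(y)\setminus0\},\qquad \Phi_t(x,y,\pm v)=(x,y,\pm e^tv).$$

The group $\Gamma$ acts on $\mathcal G$ and commutes with $\Phi_t$.

**Lemma 1.** *Let $z_n,z_n'\in\mathcal G$ lie over $(x_n,y_n),(x_n',y_n')$ and converge to points over $(x,y),(x',y')$. Suppose that $\Phi_{t_n}z_n=g_nz_n'$ with distinct $g_n$. Then $|t_n|\to\infty$. If $t_n\to-\infty$, then $g_n\to x$. If $t_n\to+\infty$, then*

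$$g_n\to y,\qquad g_n^{-1}\to x',\qquad \|Dg_n^{-1}(x_n)\|\to0,\qquad\|Dg_n(y'_n)\|\to0 .$$

*Proof.* Pass to a subsequence with $g_n\to a$ and $g_n^{-1}\to b$. The norms of $\rho_1(g_n^{\pm1})$ tend to infinity, since the determinants are one and the projective limits have rank one.

If $y'\neq b$, then $y=a$. Hence $x\ne a$ and $x'=b$. Transversality gives $e^{t_n}|v_n|=|\rho_1(g_n)v_n'|\to\infty$ and the two limits of derivatives.

If $y'=b$, then $x'\ne b$. Hence $x=a$ and $y\ne a$, and $e^{-t_n}|v_n'|=|\rho_1(g_n^{-1})v_n|\to\infty$. ∎

In particular, $\Gamma$ acts properly discontinuously on $\mathcal G$. The next lemma says that long flights outside a compact part are single cusp excursions.

**Lemma 2.** *There is a compact $K_0\subset\mathcal G$ such that every flow line meets $\Gamma K_0$, and such that the following hold for every compact $K\subset \mathcal G$.*

*(a) For each $T>0$ there is a finite set $\Pi$ of parabolic points with the following property, for all but finitely many $g$. If $z\in K$, $t\ge0$, $\Phi_tz\in gK$, and $\Phi_uz\notin\Gamma K_0$ for $T\le u\le t-T$, then $g\Pi\cap\Pi\ne\emptyset$.*

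*(b) For each finite set $\Pi$ of parabolic points there is a finite $Q\subset\Gamma$ with the following property. If $g\Pi\cap\Pi\neq\emptyset$, $z\in K$, $\Phi_tz\in gK$, and $\Phi_uz\in hK$ with $0\le u\le t$, then $h\in Q\cup gQ$.*

*Proof.* Choose $R_0$ so that the translates of the closed ball $B(o,R_0)$ cover the complement of the horoballs. Let $K_0$ consist of the $(x,y,\pm v)$ with $|v|=1$ such that some geodesic from $x$ to $y$ meets this ball. It is compact, and every flow line meets $\Gamma K_0$.

We may assume $K\supset K_0$. Choose $R\ge R_0$ so that every geodesic with the endpoints of a point of $K$ meets $B(o,R)$. Given $z$, let $L$ be a geodesic with the same endpoints. To each *visit* $\Phi_uz\in hK$ attach any $u^*$ with $d(L(u^*),ho)\le R$. Along any sequence of such configurations with two visits,

$$u_2-u_1\to\pm\infty\iff u_2^*-u_1^*\to\pm\infty. \tag{1}$$

To see this, normalize $h_1=1$ and $u_1=u_1^*=0$. Each of $|u_2|\to\infty$ and $|u_2^*|\to\infty$ means that $h_2$ leaves all finite sets. By Lemma 1, both signs are determined by the limiting endpoint to which $h_2$ tends.

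Apply this to the visits $z\in K$ and $\Phi_tz\in gK$, with $0^*=0$.

(a) By (1), there is $T^*$ depending only on $K,T$ such that $L([T^*,t^*-T^*])$ misses $\Gamma B(o,R_0)$. For all but finitely many $g$ this segment is nonempty, so it lies in a single horoball. That horoball meets both $B(o,R+T^*)$ and $gB(o,R+T^*)$. Let $\Pi$ be the set of centres of the horoballs meeting $B(o,R+T^*)$.

(b) Let $gp'=p$ with $p,p'\in\Pi$. By (1), $ho$ is within bounded distance of $[o,go]$. By thinness of triangles, it is within bounded distance of $[o,p)\cup g[o,p')$. The distance to $\Gamma o$ tends to infinity along these rays. So $ho$ is within bounded distance of $o$ or of $go$. ∎

## 3. An exact smooth coding

A function is *Gevrey* if locally, in analytic charts, $|\partial^Jf|\le CR^{|J|}(J!)^2$. This class is stable under products, derivatives and composition with analytic maps, and it contains cutoff functions.

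### 3.1 Sections

**Lemma 3.** *There is a finite set $\mathcal A$ and, for each $a\in\mathcal A$, a finite group $H_a<\Gamma$ with the following $H_a$-invariant data: a compact set $B_a\subset Y$, a Euclidean norm $\|\cdot\|_a$ on $V_1$, and a Gevrey function $f_a:\mathcal F^2\to[0,1]$ with $\operatorname{supp}f_a\cap\Lambda^2\subset B_a$. They can be chosen so that, with*

$$S_a=\{(\omega,\pm v)\in\mathcal G:\omega\in B_a,\ \|v\|_a=1\},$$

*the sets $gS_a$ ($a\in\mathcal A$, $g\in\Gamma/H_a$) are pairwise disjoint, and at each point of the projection of $K_0$ to $Y$ some $f_a$ equals $1$.*

*Proof.* Let $z\in K_0$ have stabilizer $H$. Choose an $H$-invariant Euclidean norm in which the vector of $z$ has length one. By proper discontinuity, $z$ has a neighbourhood

$$\{(\omega,\pm v):\omega\in B,\ |\log\|v\||\le\varepsilon\},$$

with $B$ compact and $H$-invariant, that is disjoint from its translates by $\Gamma\setminus H$. Choose a smaller compact neighbourhood $B'\subset\operatorname{int}B$. Finitely many such $B'$ cover the projection of $K_0$. We treat them one at a time.

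The translates of the sections already constructed form a closed set that meets each flow line discretely. So each $\omega\in B'$ has a compact neighbourhood $B_\omega\subset B$ and an open interval $J_\omega\subset(-\varepsilon,\varepsilon)$ such that the points over $B_\omega$ with $\log\|v\|\in J_\omega$ avoid this set. Cover $B'$ by the interiors of finitely many $B_\omega$ and choose distinct $t_\omega\in J_\omega$. Add the sections with data $(H,\,HB_\omega,\,e^{-t_\omega}\|\cdot\|)$. Disjointness is preserved.

In the end the projection of $K_0$ is covered by $H_a$-invariant compact sets $B_a'\subset\operatorname{int}B_a$. Take $f_a=1$ on $B_a'$ with the required support, and average it over $H_a$. ∎

Let $S$ be the union of all sections $gS_a$. Define the invariant *stopping probability* $\phi:S\to[0,1]$ by $\phi=f_a^2\circ g^{-1}$ on $gS_a$. Compactness, disjointness and proper discontinuity give constants $t_0,T>0$ such that:

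* successive crossings of $S$ by a flow line are at least $t_0$ apart;
* every point of $\Gamma K_0$ is at flow distance less than $T$ from a crossing where $\phi=1$.

### 3.2 Charts

**Lemma 4.** *There are $\theta_0<1$ and continuous $\Gamma$-invariant families of Euclidean norms $\|\cdot\|^-_z$ on $T_x\mathcal F$ and $\|\cdot\|_z^+$ on $T_y\mathcal F$, for $z\in S$ over $(x,y)$, such that*

$$\|\cdot\|^-_{z'}\le\theta_0\|\cdot\|^-_z,\qquad \|\cdot\|^+_{z}\le\theta_0\|\cdot\|^+_{z'}$$

*whenever $z'\in S$ comes after $z$ on the same flow line.*

*Proof.* Let $\kappa\ge0$ be continuous on $\mathcal G$, with compact support $K$, and equal to one on all $\Phi_{[-t_0,t_0]}S_a$. For $z\in\mathcal G$ put

$$(\|u\|^-_z)^2=\int_0^\infty\sum_{h\in\Gamma}\kappa(h^{-1}\Phi_tz)\,|Dh^{-1}(x)u|^2\,dt .$$

This is $\Gamma$-invariant. Let $\epsilon(L)$ be the supremum of $\|Dh^{-1}(x)\|$ over all $z\in K$, $t\geq L$ and $h$ with $\Phi_tz\in hK$. By Lemma 1, $\epsilon(L)\to0$.

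For $z\in K$ and $|u|=1$, the integral over $[0,L]$ is at most a constant $C_L$. The rest of the integral is zero or, restarting at the first visit to $\Gamma K$ from time $L$ on, is an integral of the same form for a point of $K$ and a vector of length at most $\epsilon(L)$. Choose $L$ with $\epsilon(L)\le\frac12$ and iterate. The whole integral is then at most $C=\frac43C_L$, and its tail beyond any $L'$ is at most $C\epsilon(L')^2$. This proves continuity.

For $z\in S_a$, the interval $[0,t_0]$ contributes at least $t_0|u|^2$. Hence $(\|u\|^-_{z'})^2\le(1-t_0/C)(\|u\|_z^-)^2$. For $\|\cdot\|^+$, use $y$ in place of $x$ and integrate over $(-\infty,0]$. ∎

Fix $\theta\in(\theta_0,1)$. Cover each $B_a$ by finitely many small open boxes $O_i=O_i^-\times O_i^+\subset\mathcal F^2$, indexed by the $i\in I$ with $a(i)=a$. Give $O_i^\pm$ analytic coordinates that are isometric at the centre for the norms of Lemma 4, with values in the ball of radius $\frac14$ in $\mathbb R^D$. For small enough boxes the following hold.

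**(C1)** Every point of $O_i^\mp$ is transverse to every point of $O_i^\pm\cap\Lambda$.

**(C2)** If the flow line over $(x,gy)\in Y\cap O_i\cap gO_j$ crosses $S_{a(i)}$ and later $gS_{a(j)}$, then $\|Dg^{-1}(x)\|<\theta$ and $\|Dg(y)\|<\theta$ in these coordinates.

Choose Gevrey functions $\psi_i\ge0$, compactly supported in $O_i$, with $\sum_{a(i)=a}\psi_i^2=1$ on $B_a$. Put $\eta_i=|H_{a(i)}|^{-1/2}f_{a(i)}\psi_i$.

### 3.3 Counting closed orbits

Let $i,j\in I$, $g\in\Gamma$ and $\omega\in Y$. If $\eta_i(\omega)\eta_j(g^{-1}\omega)\ne0$, the flow line over $\omega$ meets $S_{a(i)}$ at a point $z$ and $gS_{a(j)}$ at a point $\Phi_tz$. If moreover $t>0$, put

$$w_{ijg}(\omega)=\eta_i(\omega)\,\eta_j(g^{-1}\omega)\prod_{0<u<t,\ \Phi_uz\in S}\big(1-\phi(\Phi_uz)\big).$$

In all other cases put $w_{ijg}(\omega)=0$.

A *word* of length $n$ is a sequence $\mathbf g=(i_0,g_1,i_1,\dots,g_n,i_n)$ with $i_n=i_0$. Let $\gamma_{\mathbf g}=g_1\cdots g_n$. If $\gamma_{\mathbf g}$ is loxodromic, put $\omega_{\mathbf g}=(\gamma_{\mathbf g}^-,\gamma_{\mathbf g}^+)$ and

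$$w(\mathbf g)=\prod_{\nu=1}^n w_{i_{\nu-1}i_\nu g_\nu}\big((g_1\cdots g_{\nu-1})^{-1}\omega_{\mathbf g}\big).$$

Otherwise put $w(\mathbf g)=0$.

**Proposition 5.** *Let $\Psi$ be a conjugation-invariant function on loxodromic elements. If $\Psi\geq0$, or if either side converges absolutely, then*

$$\sum_{n\ge1}\frac1n\sum_{|\mathbf g|=n}w(\mathbf g)\Psi(\gamma_{\mathbf g})=\sum_c\sum_{k\ge1}\frac1{k|F_c|}\sum_{f\in F_c}\Psi(\gamma_c^kf).$$

*Proof.* Fix $c$ and a representative $\omega\in Y$ with stabilizer $\Gamma_\omega$. List the crossings of its flow line in order as $z_b$, $b\in\mathbb Z$, and put $\phi_b=\phi(z_b)$. The finite group $F_c$ fixes every $z_b$, and $\gamma_cz_b=z_{b+N}$ for some $N\ge1$. Since the flow line meets $\Gamma K_0$, some $\phi_b$ equals $1$.

Call $(h,i)\in\Gamma\times I$ a *state over $b$* if $z_b\in hS_{a(i)}$. By disjointness of the sections and the definition of $\eta_i$,

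$$\sum_{(h,i)\text{ over }b}\eta_i(h^{-1}\omega)^2=\phi_b. \tag{2}$$

Given a word of nonzero weight with $\omega_{\mathbf g}\in\Gamma\omega$, choose $h_0$ with $h_0\omega_{\mathbf g}=\omega$ and put $h_\nu=h_0g_1\cdots g_\nu$. The $(h_\nu,i_\nu)$ are states over integers $b_0<\dots<b_n$, and $h_n=\delta h_0$ for some $\delta=\gamma_c^kf$ with $k\ge1$. In particular $b_n=b_0+kN$. The weight of the word is

$$\prod_{\nu=0}^{n-1}\eta_{i_\nu}(h_\nu^{-1}\omega)^2\prod_{b_0<b<b_n,\ b\notin\{b_\nu\}}(1-\phi_b).$$

This identifies these words with the $\Gamma_\omega$-orbits of such sequences of states of nonzero weight. Each orbit has exactly $|F_c|$ representatives with $1\le b_0\le N$.

Fix $\delta$ and sum over the states using (2). The result is $N$-periodic in $b_0$, so we may sum over $1\le b_0\le kN$ and divide by $k$. Each $n$-element subset of $\mathbb Z/kN$ then arises from $n$ choices of $b_0$, which cancels the factor $1/n$. So the coefficient of $\Psi(\delta)$ is

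$$\frac1{k|F_c|}\sum_{\emptyset\ne E\subset\mathbb Z/kN}\ \prod_{b\in E}\phi_b\prod_{b\notin E}(1-\phi_b)=\frac{1-\prod_{b\in \mathbb Z/kN}(1-\phi_b)}{k|F_c|}=\frac1{k|F_c|}.\qquad∎$$

### 3.4 The weights near a cusp

For each parabolic point $p$ fix a finite-index subgroup $\Delta_p<\Gamma_p$, to be specified in Section 5. A *cusp family* is a set of triples $(i,j,mg_0)$, where $i,j,g_0$ are fixed, $m$ runs through all but finitely many elements of $\Delta_p$, and

$$p\in O_i^+,\qquad p':=g_0^{-1}p\in O_j^-.$$

**Proposition 6.** *There is a set $\mathcal B$ of triples $(i,j,g)$, the disjoint union of a finite set and finitely many cusp families, with the following properties.*

1. *Outside $\mathcal B$ we have $w_{ijg}=0$.*
2. *For $(i,j,g)\in\mathcal B$, $w_{ijg}$ has a Gevrey extension to $\mathcal F^2$ with compact support in $O_i\cap gO_j$. The derivative bounds of (C2) hold on this support.*
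3. *On each cusp family the extension is $w^{\rm out}(\omega)\,w^{\rm in}(g^{-1}\omega)$, where $w^{\rm out}$ and $w^{\rm in}$ are independent of $m$, Gevrey, and compactly supported in $O_i$ and $O_j$ respectively.*

*Proof.* For a section $\Sigma=hS_e$, define functions on $\mathcal F^2$ by

$$\phi_\Sigma=f_e^2\circ h^{-1},\qquad t_\Sigma(x,y)=\log\big(|v|/\|\rho_1(h)^{-1}v\|_e\big),$$

where $v$ spans the first line of $y$. The function $t_\Sigma$ is analytic, and over $hB_e$ it is the time at which the flow crosses $\Sigma$. Let $\Theta$ be Gevrey, equal to $0$ on $(-\infty,0]$ and to $1$ on $[t_0,\infty)$.

Fix $i,j$ and write $\Sigma_0=S_{a(i)}$, $\Sigma_1=S_{a(j)}$. On $Y$ we have

$$w_{ijg}=\eta_i\,(\eta_j\circ g^{-1})\,\Theta(t_{g\Sigma_1}-t_{\Sigma_0})\prod_\Sigma\big[1-\phi_\Sigma\,\Theta(t_\Sigma-t_{\Sigma_0})\,\Theta(t_{g\Sigma_1}-t_\Sigma)\big].$$

Here $\Sigma$ runs over the finitely many sections that meet a flow segment from $\Sigma_0$ to $g\Sigma_1$. The right side is Gevrey on $\mathcal F^2$. The strict bounds of (C2) hold on the compact closure of $\{\omega\in Y:w_{ijg}(\omega)\ne0\}$. Multiplying by a cutoff near that set gives property 2 for any single triple.

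Apply Lemma 2(a) with $K=\bigcup S_a$ and the constant $T$ of §3.1. All but finitely many $g$ with $w_{ijg}\not\equiv0$ lie in finitely many cosets $\Delta_pg_0$ with $p,p'\in\Pi$. Along such a coset $g\to p$ and $g^{-1}\to p'$, so distinct cosets have finite intersection. Keep only the cosets on which $w_{ijg}\not\equiv0$ infinitely often. For these, Lemma 1 gives $p\in O_i^+$ and $p'\in O_j^-$.

By (C1), the points of $O_j^+$ are transverse to $p'$. So the time $t$ from $\Sigma_0$ to $g\Sigma_1$ tends to $+\infty$ along the coset, uniformly on the part of $Y$ where $\eta_i\,(\eta_j\circ g^{-1})\ne0$. By Lemma 2(b), all intermediate crossings lie on sections in $\mathcal Q\cup g\mathcal Q$, for a fixed finite set $\mathcal Q$ of sections. Crossings of $\mathcal Q$ occur within bounded time of $0$, and crossings of $g\mathcal Q$ within bounded time of $t$.

Thus, for all but finitely many $g$ in the coset, the intermediate crossings are the disjoint union of the crossings of $\mathcal Q$ after time $0$ and the crossings of $g\mathcal Q$ before time $t$. This gives the product formula on $Y$, with

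$$w^{\rm out}=\eta_i\prod_{\Sigma\in\mathcal Q}\big[1-\phi_\Sigma\Theta(t_\Sigma-t_{\Sigma_0})\big],\qquad w^{\rm in}=\eta_j\prod_{\Sigma\in\mathcal Q}\big[1-\phi_\Sigma\Theta(t_{\Sigma_1}-t_\Sigma)\big].$$

We use this formula as the extension. By (C1), along the coset $Dg^{-1}\to0$ on compact subsets of $O_i^-$ and $Dg\to0$ on compact subsets of $O_j^+$. So property 2 holds after moving finitely many more triples to the finite part of $\mathcal B$. ∎

## 4. Trace class operators

Let $A(x,y)$ be a matrix-valued Gevrey function with compact support in $\{|x|,|y|<\frac14\}\subset\mathbb R^{2D}$. Let $\alpha$ and $\beta$ be real analytic maps into the ball of radius $\frac14$, defined near the first and second projections of $\operatorname{supp}A$ respectively, with $\|D\alpha\|,\|D\beta\|<\theta$.

Write $\mathbf e(t)=e^{2\pi it}$ and $\mathsf g(\lambda,\mu)=|\lambda|^{1/3}-|\mu|^{1/3}$. Define a matrix $T(A,\alpha,\beta)$, with rows $(\lambda,\mu)\in\mathbb Z^{2D}$ and columns $(\lambda',\mu')\in\mathbb Z^{2D}$, by the entries

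$$e^{\mathsf g(\lambda,\mu)-\mathsf g(\lambda',\mu')}\iint A(x,y)\,\mathbf e\big(\lambda'\cdot\alpha(x)-\lambda\cdot x+\mu'\cdot y-\mu\cdot\beta(y)\big)\,dx\,dy. \tag{3}$$

**Lemma 7.** *The entries (3) are $O\big(\exp(-c(|\lambda|^{1/3}+|\mu|^{1/3}+|\lambda'|^{1/3}+|\mu'|^{1/3}))\big)$ for some $c>0$. Hence $T(A,\alpha,\beta)$ is trace class on vector-valued $\ell^2(\mathbb Z^{2D})$.*

*Suppose further that $A$ is jointly Gevrey and $\alpha,\beta$ are jointly analytic in a parameter, and that the hypotheses hold on a fixed compact set containing the supports. Then $T$ is a smooth function of the parameter in trace norm.*

*Proof.* Put $d_1=(|\lambda|-\theta|\lambda'|)_+$ and $d_2=(|\mu'|-\theta|\mu|)_+$. We first show that the $x$-integral is $O(e^{-c\sqrt{d_1}})$. Assume $d_1>0$. Let $u=\lambda/|\lambda|$, $\partial=u\cdot\nabla_x$ and $N=\lceil\sqrt{d_1}\rceil$.

The map $\alpha$ extends holomorphically to a complex neighbourhood on which $\|D\alpha\|\le\theta$. So $F(z)=\mathbf e(\lambda'\cdot\alpha(z)-\lambda\cdot z)$ satisfies $|F(x-itu)|\le e^{-2\pi td_1}$ for small $t\geq0$. Put

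$$J(t)=\int\sum_{k=0}^N\frac{(-it)^k}{k!}\,\partial^kA(x,y)\,F(x-itu)\,dx .$$

Integration by parts gives

$$J'(t)=i\,\frac{(-it)^N}{N!}\int\partial^{N+1}A(x,y)\,F(x-itu)\,dx .$$

Suppose $|\partial^kA|\le CR^k(k!)^2$, and take $t_1=\varepsilon/N$ with $\varepsilon$ small and $4\varepsilon R\le1$. Then $|J(t_1)|\le C'e^{-2\pi\varepsilon d_1/N}$ and $\int_0^{t_1}|J'|\le C'2^{-N}$. This gives the required bound for $J(0)$.

The same argument applies in $y$. Taking the geometric mean of the two bounds, the double integral is $O(e^{-c\sqrt{d_1}-c\sqrt{d_2}})$. Moreover,

$$\mathsf g(\lambda,\mu)-\mathsf g(\lambda',\mu')\le d_1^{1/3}+d_2^{1/3}-(1-\theta^{1/3})\big(|\lambda'|^{1/3}+|\mu|^{1/3}\big).$$

Since $|\lambda|\le d_1+|\lambda'|$ and $|\mu'|\le d_2+|\mu|$, the stated bound follows. The trace norm is at most the sum of the absolute values of the entries.

Derivatives in a parameter produce integrals of the same kind multiplied by polynomials in $\lambda',\mu$. The bounds are locally uniform, which proves the last assertion. ∎

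**Lemma 8.** *Let $T_\nu=T(A_\nu,\alpha_\nu,\beta_\nu)$ for $\nu\in\mathbb Z/n$. Then*

$$\operatorname{tr}(T_1\cdots T_n)=\sum\frac{\operatorname{tr}\big(A_1(x_1,y_1)\cdots A_n(x_n,y_n)\big)}{\det(1-D\alpha_n\cdots D\alpha_1)\,\det(1-D\beta_1\cdots D\beta_n)} .$$

*The sum is over the solutions of $x_{\nu+1}=\alpha_\nu(x_\nu)$, $y_{\nu-1}=\beta_\nu(y_\nu)$ with $(x_\nu,y_\nu)\in\operatorname{supp}A_\nu$.*

*Proof.* The trace is an absolutely convergent sum of cyclic products of entries, in which the factors $e^{\mathsf g}$ cancel. Insert $\exp(-\pi\varepsilon^2\sum_\nu(|\lambda_\nu|^2+|\mu_\nu|^2))$ and apply Poisson summation. The trace becomes the limit as $\varepsilon\to0$ of

$$\int\operatorname{tr}(A_1\cdots A_n)\prod_\nu\delta_\varepsilon\big(x_{\nu+1}-\alpha_\nu(x_\nu)\big)\,\delta_\varepsilon\big(y_{\nu-1}-\beta_\nu(y_\nu)\big),$$

where $\delta_\varepsilon$ is the periodized Gaussian approximate identity. Its arguments have norm less than $\frac12$, so only their zeros contribute. The Jacobian of the map formed by all these arguments is, up to sign, the stated denominator. That denominator is positive because $\theta<1$. A change of variables finishes the proof. ∎

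## 5. Sums over a parabolic subgroup

Fix a parabolic point $p$. We use the following result of Zhu–Zimmer [ZZ, Proposition 4.2 and Theorem 8.1]: all eigenvalues of elements of $\rho_k(\Gamma_p)$ have modulus one, and this group is virtually nilpotent and a cocompact lattice in its Zariski closure. In particular it is finitely generated.

Since $\rho_1$ has finite kernel, $\Gamma_p$ has a finitely generated torsion-free nilpotent subgroup $\Delta=\Delta_p$ of finite index. We choose it so that its image under $\chi\oplus\rho_1\oplus\dots\oplus\rho_r$ has connected complex Zariski closure.

A connected nilpotent algebraic group is the direct product of a torus and a unipotent group. So on $\Delta$ the Jordan decomposition $\rho_k=\rho_k^{\rm s}\rho_k^{\rm u}$ gives two commuting representations, and $\rho_k^{\rm s}$ is a sum of unitary characters over $\mathbb C$. The same holds for $\chi$. By Mal'cev's theorems [Ra, Chapter II], $\Delta$ is a cocompact, Zariski dense lattice in a simply connected nilpotent Lie group $U$, and the unipotent parts extend to unipotent representations of $U$.

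Identify $U$ with its Lie algebra and fix a Euclidean norm $|\cdot|$ on it. The matrix entries of $\rho_k(m^{\pm1})$ and $\chi(m)$ are then *quasi-polynomials* in $m\in\Delta$, meaning finite sums of unitary characters times polynomials. The number of $m\in\Delta$ with $|m|\le L$ grows polynomially in $L$.

Let $N_k$ be a rank one map with image $\xi_k(p)$ and kernel $\xi_k^*(p)$. Both Jordan parts preserve this line and this hyperplane. After shrinking $\Delta$ to remove signs, $N_k$ is fixed under left and right multiplication by $\rho_k^{\rm s}(\Delta)$ and $\rho_k^{\rm u}(U)$.

As $m\to\infty$ in $\Delta$, the matrix $\rho_k(m)$ tends to infinity in norm and tends projectively to $N_k$. By cocompactness, the same holds for $\rho_k^{\rm u}(n)$ as $n\to\infty$ in $U$. Choose a linear form $l_k$ with $l_k(N_k)=1$, and define real polynomials

$$q_k(n)=l_k(\rho_k^{\rm u}(n)),\qquad q_{r+k}(n)=q_k(n^{-1}).$$

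Then $|q_k|\to\infty$ and $\rho_k^{\rm u}/q_k\to N_k$ at infinity.

A rational function on a real vector space that tends to zero at infinity is $O(|n|^{-\varepsilon})$ for some $\varepsilon>0$, by Tarski–Seidenberg. Hence $1/q_k=O(|n|^{-\varepsilon})$ and, for large $m\in\Delta$,

$$\rho_k(m)=q_k(m)\big(N_k+E_k(m)\big),\qquad\rho_k(m^{-1})=q_{r+k}(m)\big(N_k+E_{r+k}(m)\big). \tag{4}$$

Here $E(m)=(E_1(m),\dots,E_{2r}(m))=O(|m|^{-\varepsilon})$, and each $q_kE_k$ has quasi-polynomial entries.

Let $X_1,\dots,X_d$ be a basis of left-invariant vector fields on $U$, and let $X^J$ denote a product of them. Since $N_k\,d\rho_k^{\rm u}(X_i)=d\rho_k^{\rm u}(X_i)\,N_k=0$, we also have

$$X^Jq_k/q_k=O(|n|^{-\varepsilon})\qquad(|J|\ge1,\ 1\le k\le2r). \tag{5}$$

A single $\varepsilon$ suffices, because every polynomial on $U$ is annihilated by all sufficiently long products $X^J$.

**Proposition 9.** *Let $P$ be a quasi-polynomial. The series*

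$$\sum_{m\in\Delta,\ |m|\text{ large}}P(m)\prod_{k=1}^{2r}|q_k(m)|^{-z_k}$$

*extends meromorphically to $\mathbb C^{2r}$. Its poles lie on hyperplanes $a\cdot z\in\mathbb Z$, where $a$ belongs to a finite subset of $\mathbb Z_{>0}^{2r}$ independent of $P$.*

*Proof.* We may assume $P=\upsilon P_0$, with $\upsilon$ a unitary character and $P_0$ a polynomial. Fix $R$ and work on $\Omega_R=\{z:\operatorname{Re}z_k>-R\text{ for all }k\}$. The series converges there when $\operatorname{Re}z_1$ is large.

Let $\psi$ be smooth, zero on a large ball containing the zeros of the $q_k$, and one near infinity. Put $F_z=\psi P_0\prod|q_k|^{-z_k}$. Up to finitely many entire terms, the series is $\sum\upsilon(m)F_z(m)$.

*Step 1: reduction to an integral.* The operator $\mathcal D=-\sum X_i^2$ is elliptic and self-adjoint on the flat Hermitian line bundle over the compact manifold $\Delta\backslash U$ defined by $\upsilon$. Its kernel consists of the constants if $\upsilon=1$, and is zero otherwise. The measure $\sum\upsilon(m)\delta_m$ is a distributional section of this bundle. So for every large $N$,

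$$\sum_m\upsilon(m)\delta_m=c_0+\mathcal D^Nh_N,$$

where $c_0$ is a constant and $h_N$ is continuous and bounded on $U$. For $\operatorname{Re}z_1$ large, it follows that

$$\sum_m\upsilon(m)F_z(m)=c_0\int_UF_z+\int_Uh_N\,\mathcal D^NF_z. \tag{6}$$

Near infinity, $\mathcal D^NF_z$ is a sum of terms

$$(\text{polynomial in }z)\cdot X^{J_0}P_0\cdot\prod_k|q_k|^{-z_k}\cdot\prod_{\nu=1}^L\frac{X^{J_\nu}q_{k_\nu}}{q_{k_\nu}},$$

with $|J_\nu|\ge1$ for $\nu\geq1$ and $\sum_{\nu\ge0}|J_\nu|=2N$. In a nonzero term all $|J_\nu|$ are bounded independently of $N$. So $L\to\infty$ as $N\to\infty$. By (5), the last integral in (6) is holomorphic on all of $\Omega_R$ once $N$ is large.

*Step 2: the integral $\int F_z$.* Substitute $n=y/|y|^2$. The integral is now over a bounded set, and $P_0$, the $q_k$ and the volume density become polynomials divided by powers of $|y|^2$.

We use Hironaka's theorem as in [At]. It provides a proper real analytic map, an isomorphism away from $y=0$, under which $|y|^2$, the numerators of the $q_k$ and the Jacobian become monomials times nonvanishing analytic functions, in local coordinates $u_1,\dots,u_d$.

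Let $a_{ik}$ be the order of $1/q_k$ along $\{u_i=0\}$. If this hyperplane lies over $y=0$, then $a_{ik}>0$ for all $k$, because $|q_k|\to\infty$. Otherwise $a_{ik}=0$ for all $k$. A partition of unity therefore writes $\int F_z$ as a finite sum of integrals over orthants,

$$\int_{u_i>0}\ \prod_iu_i^{a_i\cdot z+b_i}\,H(u,z)\,du .$$

Here $H$ is smooth and compactly supported in $u$ and entire in $z$. The $b_i$ are integers, and $b_i\ge0$ when $a_i=0$. Repeated integration by parts continues each integral meromorphically, with poles only where $a_i\neq0$ and $a_i\cdot z+b_i$ is a negative integer. ∎

## 6. Proof of Theorem B

### 6.1 The operators

Let $\mathcal E=\bigwedge\mathbb C^D\otimes\bigwedge\mathbb C^D=\mathcal E^+\oplus\mathcal E^-$, graded by the parity of the total degree. Put

$$\mathcal H^\pm=\bigoplus_{i\in I}\ell^2(\mathbb Z^{2D})\otimes W\otimes\mathcal E^\pm .$$

For $(i,j,g)\in\mathcal B$, let $\alpha$ be $g^{-1}$ read from the chart $O_i^-$ to $O_j^-$. Let $\beta$ be $g$ read from $O_j^+$ to $O_i^+$. For $y=([v_1],\dots,[v_r])$ put

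$$\tau_k(y)=\log\big(\|\rho_k(g)v_k\|_{a(i)}/\|v_k\|_{a(j)}\big),$$

where for $k\ge2$ both norms mean $|\cdot|$. Let $T_{ijg}(s)=T(A,\alpha,\beta)$ with

$$A(x,y)=w_{ijg}(x,gy)\,e^{-s\cdot\tau(y)}\ \chi(g)\otimes\textstyle\bigwedge\big(D\alpha(x)^{\mathsf T}\big)\otimes\bigwedge\big(D\beta(y)\big).$$

By Proposition 6 and Lemma 7, this is an entire family of trace class operators. Let $\mathcal L(s)=\mathcal L^+(s)\oplus\mathcal L^-(s)$ be the block operator whose $(i,j)$ block is $\sum_gT_{ijg}(s)$.

### 6.2 Continuation of the operators

It suffices to treat the sum over one cusp family $g=mg_0$. For a small tuple $E=(E_1,\dots,E_{2r})$ of real matrices, let $\beta_E$ be the projective map given by the $(N_k+E_k)\rho_k(g_0)$. Let $\alpha_E$ be the one given by the $\rho_k(g_0)^{-1}(N_k+E_{r+k})$. Define $\tau_E$ like $\tau$, with $(N_k+E_k)\rho_k(g_0)$ in place of $\rho_k(g)$.

At $E=0$ these matrices have kernels $\xi_k^*(p')$ and $\xi_k^*(p)$ respectively. By (C1), the maps $\beta_E,\tau_E$ are therefore jointly analytic for small $E$ and $y$ near any compact subset of $O_j^+$. The same holds for $\alpha_E$ on $O_i^-$. Also $\alpha_0\equiv p'$ and $\beta_0\equiv p$.

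Let $\mathsf T(E,s)=T(A_E,\alpha_E,\beta_E)$ with

$$A_E(x,y)=w^{\rm out}(x,\beta_Ey)\,w^{\rm in}(\alpha_Ex,y)\,e^{-s\cdot\tau_E(y)}\textstyle\bigwedge\big(D\alpha_E(x)^{\mathsf T}\big)\otimes\bigwedge\big(D\beta_E(y)\big).$$

By (4) and Proposition 6, for all but finitely many $m$,

$$T_{i,j,mg_0}(s)=\prod_{k=1}^r|q_k(m)|^{-s_k}\ \chi(mg_0)\otimes\mathsf T(E(m),s). \tag{7}$$

In particular, the sum over $m$ converges in trace norm when all $\operatorname{Re}s_k>-R$ and $\operatorname{Re}s_1$ is large in terms of $R$.

By Lemma 7 we have a Taylor expansion in trace norm, locally uniformly in $s$:

$$\mathsf T(E,s)=\sum_{|J|<N}E^J\,\mathsf T_J(s)+O(|E|^N).$$

Each $\mathsf T_J(s)$ is a finite sum of entire families of rank at most one. Indeed, since $\alpha_0$ and $\beta_0$ are constant, any $E$-derivative of the integrand of (3) at $E=0$ is a finite sum of constant matrices times

$$f_1(x)f_2(y)\,P_1(\mu)P_2(\lambda')\,\mathbf e(\lambda'\cdot p'-\lambda\cdot x+\mu'\cdot y-\mu\cdot p).$$

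Here $P_1,P_2$ are polynomials, and $f_1,f_2$ are compactly supported Gevrey functions that are entire in $s$. The corresponding entry (3) is a summable function of $(\lambda,\mu)$ times a summable function of $(\lambda',\mu')$.

Insert the expansion into (7). The remainder is $O(|m|^{-\varepsilon N})$, and the other factors grow at most polynomially. So for large $N$ the sum of the remainders is holomorphic on $\{\operatorname{Re}s_k>-R\text{ for all }k\}$. The coefficient of $\mathsf T_J(s)$ is

$$\sum_mE(m)^J\,\chi(mg_0)\prod_{k=1}^r|q_k(m)|^{-s_k}.$$

Write $E_k=(q_kE_k)\,q_k\,|q_k|^{-2}$. Then each entry of this coefficient is a series as in Proposition 9, evaluated at $z=(s,0)+b$ with $b\in\mathbb Z^{2r}$. The vectors $a$ in that proposition have positive entries, so this affine subspace lies in no polar hyperplane. The coefficient is therefore meromorphic in $s$.

Since $R$ is arbitrary, $\mathcal L^\pm$ has the structure stated in Theorem B. For operators $K_\nu$ of rank at most one, $\det(1-H-\sum z_\nu K_\nu)$ has degree at most one in each $z_\nu$. Hence $\det(1-\mathcal L^\pm(s))$ is meromorphic on $\mathbb C^r$.

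### 6.3 The determinant identity

Put

$$\mathsf M(s)=\sum_{(i,j,g)\in\mathcal B}\|\chi(g)\|\,\sup\big\{|e^{-s\cdot\tau(y)}|:(x,gy)\in Y,\ w_{ijg}(x,gy)\ne0\big\},$$

with an empty supremum read as zero. At these points $\tau_1$ is the flight time, so $\tau_1\ge t_0$. On a cusp family $e^{\tau_k}\asymp|q_k(m)|$. By dominated convergence there is $s_0$ such that $\mathsf M(s)<1$ on the region

$$\operatorname{Re}s_1\ge s_0,\qquad0\le\operatorname{Re}s_k\le1\quad(k\ge2).$$

Increase $s_0$ so that the series defining $\mathcal L(s)$ converges in trace norm there. On this region,

$$\sum_{|\mathbf g|=n}w(\mathbf g)\,\|\chi(\gamma_{\mathbf g})\|\,|e^{-s\cdot\ell(\gamma_{\mathbf g})}|\le\mathsf M(s)^n, \tag{8}$$

because the values of $\tau$ along a word add up to $\ell(\gamma_{\mathbf g})$.

Let $\operatorname{rad}$ denote spectral radius. Since $F_c$ is finite and normalized by $\gamma_c$, we have $\operatorname{rad}\chi(\gamma_c^kf)=(\operatorname{rad}\chi(\gamma_c))^k$. So Proposition 5 and (8) give

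$$\sum_c\sum_{k\ge1}\frac1k\Big(\operatorname{rad}\chi(\gamma_c)\,e^{-s_0\ell_1(\gamma_c)}\Big)^k<\infty. \tag{9}$$

All $\ell_k(\gamma_c)$ are positive. Hence the product $\zeta$ converges whenever $\operatorname{Re}s_1\ge s_0$ and all $\operatorname{Re}s_k\ge0$.

Now expand $\operatorname{tr}\mathcal L^\pm(s)^n$ over words and apply Lemma 8. For a word with product $\gamma$, a solution in that lemma gives an attracting fixed point $x_1$ of $\gamma^{-1}$ and an attracting fixed point $y_n$ of $\gamma$ in $\mathcal F$. So $\gamma$ has infinite order, and along a subsequence $\gamma^l\to a$ and $\gamma^{-l}\to b$ with $a,b\in\Lambda$. These limits attract dense open subsets of $\mathcal F$. Hence $y_n=a$ and $x_1=b$. Since $(x_1,y_n)\in O_{i_0}$, (C1) gives $a\ne b$.

Thus $\gamma$ is loxodromic, and the only possible solution is the one determined by $(\gamma^-,\gamma^+)\in Y$. In particular, the traces depend only on the values of the weights on $Y$. Conversely, every word of nonzero weight gives a solution.

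For matrices $B_1,B_2$, the trace of $\bigwedge B_1\otimes\bigwedge B_2$ on $\mathcal E^+$ minus its trace on $\mathcal E^-$ is $\det(1-B_1)\det(1-B_2)$. This cancels the denominator in Lemma 8, and we obtain

$$\operatorname{tr}\mathcal L^+(s)^n-\operatorname{tr}\mathcal L^-(s)^n=\sum_{|\mathbf g|=n}w(\mathbf g)\operatorname{tr}\chi(\gamma_{\mathbf g})\,e^{-s\cdot\ell(\gamma_{\mathbf g})}.$$

The denominators are at least $(1-\theta)^{2D}$, so by (8) each of the two traces is $O(\mathsf M(s)^n)$. It follows that $\det(1-\mathcal L^\pm)=\exp(-\sum_n\frac1n\operatorname{tr}(\mathcal L^\pm)^n)\neq0$ on our region. Proposition 5 now gives

$$\frac{\det(1-\mathcal L^+(s))}{\det(1-\mathcal L^-(s))}=\exp\Big(-\sum_c\sum_{k\ge1}\frac{e^{-ks\cdot\ell(\gamma_c)}}{k}\cdot\frac1{|F_c|}\sum_{f\in F_c}\operatorname{tr}\chi(\gamma_c^kf)\Big).$$

The inner average is the trace of $\chi(\gamma_c)^k$ on $W^{F_c}$, so the right side is $\zeta(s;\chi)$. This proves Theorem B. ∎

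## 7. Proof of Theorem A

An elementary group has at most two primitive closed orbits, and the theorem is immediate. Otherwise $\Gamma$ is relatively hyperbolic, with $X$ the convex hull of its limit set [Bo1].

**A relatively Anosov representation.** Let $\rho_0$ be the representation of $G$ on $\bigwedge^{\dim\mathfrak n}\mathfrak g$. Its top $A$-weight is $h=\dim\mathfrak g_1+2\dim\mathfrak g_2$, and the top weight space $L=\bigwedge^{\dim\mathfrak n}\mathfrak n$ is a line. Let $L'$ be the sum of the other weight spaces.

Let $\infty$ and $0$ be the attracting and repelling points of $a_1$. Their stabilizers preserve $L$ and $L'$ respectively. Put $\xi(g\infty)=\rho_0(g)L$ and $\xi^*(g0)=\rho_0(g)L'$. The first condition of §1.2 follows from double transitivity of $G$ on $\partial\mathbb H$. The second follows from the Cartan decomposition, since $e^{-ht}\rho_0(a_t)$ tends to the projection onto $L$ along $L'$.

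We have $\det\rho_0=\pm1$. So $\rho_1=\rho_0\oplus\det\rho_0$ is a relatively Anosov representation of $\Gamma$, with $\ell_1(\gamma_c)=h\ell_c$. We apply Theorem B with $r=1$.

**Realizing $\sigma$.** We claim that every irreducible representation $\sigma$ of $M$ is the top $A$-weight space of a subrepresentation $\pi$ of a tensor power of $\mathfrak g_{\mathbb C}$.

Let $k=\dim\mathfrak g_2$. The top weight space of $\bigwedge^k\mathfrak g_{\mathbb C}\otimes\bigwedge^{k+1}\mathfrak g_{\mathbb C}$ is $(\bigwedge^k\mathfrak g_2)^{\otimes2}\otimes\mathfrak g_{1,\mathbb C}$. As a representation of $M$ this is $\mathfrak g_{1,\mathbb C}$, which is self-dual. It is also faithful. Indeed, an element of $M$ acting trivially on $\mathfrak g_1$ centralizes the transitive group $A\exp\mathfrak n$ and fixes a point of $\mathbb H$, so it is the identity.

Therefore $\sigma$ occurs as a subspace $V_\sigma$ of the top weight space of some tensor power. The space $\mathcal U(\mathfrak g)V_\sigma=\mathcal U(\bar{\mathfrak n})V_\sigma$, where $\mathcal U$ denotes the enveloping algebra, is invariant under $G=G^0M$. Its top weight space is $V_\sigma$. This proves the claim.

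**The Ruelle zeta functions.** Suppress $\chi$ from the notation $R$. By (9), all $R(s;\sigma)$ are holomorphic and nonzero on a half-plane independent of $\sigma$.

Let $\sigma$ be irreducible and let $\pi$ be as above, with top weight $\nu$. Let $\sigma_j$ be the representation of $M$ on the weight space of weight $\nu-j$, for $j\in\mathbb Z_{\ge0}$. Parabolic elements are conjugate into $M\exp\mathfrak n$, so $\chi\otimes\pi$ has non-expanding cusp monodromy. Decomposing each Euler factor by weights gives

$$R(s;\sigma)=\zeta\Big(\frac{s+\nu}h;\chi\otimes\pi\Big)\prod_{j\ge1}R(s+j;\sigma_j)^{-1},$$

where the product is finite. The first factor is meromorphic on $\mathbb C$ by Theorem B. So if all $R(\cdot\,;\sigma)$ are meromorphic on $\operatorname{Re}s>b$, then all are meromorphic on $\operatorname{Re}s>b-1$. By induction they are meromorphic on $\mathbb C$.

**The Selberg zeta functions.** Let $\sigma_j'$ be the representation of $M$ on the weight $-j$ part of the symmetric algebra of $\bar{\mathfrak n}$. Then

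$$Z(s;\sigma,\chi)=\prod_{j\ge0}R(s+j;\sigma\otimes\sigma_j').$$

The dimensions of the $\sigma_j'$ grow polynomially. By (9) and the bound $\ell_c\ge t_0/h$, the logarithm of the $j$-th factor is $O(\dim\sigma_j'\,e^{-jt_0/h})$ for large $j$, locally uniformly in $s\in\mathbb C$. So on each bounded set, $Z$ is a finite product of meromorphic functions times a holomorphic function. This proves Theorem A. ∎

**Remark.** Theorem A conflicts with the assertion in [Frd] that the Selberg zeta function of $PSL(2,\mathbb Z[e^{2\pi i/3}])$ has branch points. The trace formula in that paper is itself consistent with Theorem A. For the test function $g(x)=e^{-s|x|}$, its parabolic term has residue $\frac13$ at $s=-k$, $k\ge1$. Its cuspidal elliptic term is, up to an additive constant,

$$\frac13\int_0^\infty \frac{e^{-sx}\sinh x}{\cosh x+\frac12}\,dx,$$

which has residue $\frac23\cos(2\pi k/3)$ there. The sum is $0$ or $1$. At $s=0$ these two terms contribute $\frac12$ and the scattering term contributes $\pm\frac12$. So the residues are integers, and I believe the assertion rests on a miscalculation.
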